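\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Setup}
\newtheorem{terminology}[theorem]{Terminology}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sE}{\mathcal{E}}
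\newcommand{\sG}{\mathcal{G}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title{Specialization of tame fundamental groups at non-closed points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be an affine hyperbolic curve over an algebraically closed field of characteristic $p>0$. By a theorem of Tamagawa, its tame fundamental group changes whenever $U$ is specialized to a different, \emph{closed} point of the moduli space. We prove the same for all specializations, provided that some tame cover of $U$ dominates $\bP^1\smallsetminus\{0,1,\infty\}$ with tame ramification above $1$. This applies to all punctured curves of genus one, to the affine curves $v^d=f(u)$ with $f$ separable and $p\nmid d$, and to all sufficiently small open subsets of any curve. In particular, the generic $n$-punctured curve of genus one is determined by its tame fundamental group. We also obtain an analog for the \'etale fundamental groups of certain projective curves.
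\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In characteristic zero, the geometric fundamental group of a curve depends only on its genus and its number of punctures. In positive characteristic, Tamagawa conjectured that the tame fundamental group of a hyperbolic curve determines its moduli point \cite[Conjecture 2.2]{Tam02}. We study this conjecture for two points of which one specializes to the other. We work in the following situation.

\begin{setup}\label{setup.main}
Let $p$ be a prime, and let $g\geq 0$ and $n\geq 1$ satisfy $2g-2+n>0$. Let $M_{g,n}$ be the coarse moduli space over $\bF_p$ of smooth projective curves of genus $g$ with $n$ unordered marked points. Given $x\in M_{g,n}$, let $K$ be an algebraic closure of its residue field, $U_x\subset X_x$ the corresponding affine and projective curves over $K$, and $\Pi_x\coloneqq\pi_1^{\mathrm t}(U_x)$.

Let $y\neq x$ be a point in the closure of $x$. Choose a valuation ring $\fo\subset K$ with center $y$, and let $\kappa$ be its residue field. The pointed curve $X_x$ has a smooth model over $\fo$, which yields a surjection $\spe\colon\Pi_x\to\Pi_y$ \cite[Expos\'e XIII]{SGA1}. We say that a tame cover of $U_x$ \emph{extends} if it is the generic fiber of a tame cover of this model, that is, if its monodromy factors through $\spe$.
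\end{setup}

These groups are topologically finitely generated, so $\Pi_x\cong\Pi_y$ if and only if $\spe$ is an isomorphism. After partial results by Pop--Sa\"idi \cite{PS03} and Raynaud \cite{Ray02}, Tamagawa proved that $\spe$ is not an isomorphism when $y$ is a \emph{closed} point; his theorem covers projective curves too \cite[Theorem 8.1]{Tam04}. It is an open problem to remove the hypothesis on $y$. This is predicted by Tamagawa's conjecture, and the projective case is raised in \cite[\S0]{ST17}. See also \cite[\S2.2]{HYZ} on the lack of results at non-closed points.

Sa\"idi \cite{Sai05} and Sa\"idi--Tamagawa \cite{ST17} showed that a non-isotrivial family contains \emph{some} specialization that is not an isomorphism. Fushimi \cite{Fus25} has announced that every closed point lies in \emph{some} saturated chain of such specializations. These results do not allow one to prescribe $y$. We treat every $y$, for the following class of curves.

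\begin{terminology}
An affine hyperbolic curve $U$ \emph{lies over the tripod} if there are a connected tame cover $\tilde U\to U$ and a nonconstant morphism $\tilde U\to\bP^1\smallsetminus\{0,1,\infty\}$ whose extension to the smooth compactifications is tamely ramified above $1$. This condition is unaffected by enlarging the algebraically closed ground field.
\end{terminology}

\begin{theoremA}
Work in Setup~\ref{setup.main} and suppose that $U_x$ lies over the tripod. There is an integer $N$ prime to $p$, depending only on $x$, such that for every $y$ and $\fo$ some tame cover of $U_x$ with ramification indices dividing $N$ does not extend. In particular, $\Pi_x\not\cong\Pi_y$.
\end{theoremA}

The hypothesis is automatic in genus at most one, and it holds for families of every genus.

\begin{theoremB}
Work in Setup~\ref{setup.main}. Then $\Pi_x\not\cong\Pi_y$ in each of the following cases.
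\begin{enumerate}
\item $g\leq 1$.
\item $U_x$ is an open subset of an affine curve $v^d=f(u)$, where $d\geq2$ is prime to $p$ and $f$ is a separable polynomial of degree at least $3$.
\item $U_x\subset X_x\smallsetminus h^{-1}\{0,1,\infty\}$ for some finite $h\colon X_x\to\bP^1$ that is tame above $1$.
\end{enumerate}
Moreover, let $g\leq1$ and let $x$ be the generic point of $M_{g,n}$. Then every hyperbolic curve in characteristic $p$ with geometric tame fundamental group isomorphic to $\Pi_x$ has type $(g,n)$ and moduli point $x$.
\end{theoremB}

The bound on the ramification in Theorem A gives a statement about projective curves.

\begin{theoremC}
In the situation of Theorem A, let $Z\to X_x$ be a Galois cover of degree prime to $p$, \'etale over $U_x$, whose ramification index above every puncture is divisible by $N$. Then, for every $y$ and $\fo$, the curve $Z$ has a smooth reduction $Z_\kappa$, and $\pi_1^{\text{\'et}}(Z)\not\cong\pi_1^{\text{\'et}}(Z_\kappa)$.
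\end{theoremC}

\begin{remark}
We do not settle the problem for all curves. For example, we prove nothing about the generic point of $M_{g,n}$ for $g\geq2$. Nor do we compare two points neither of which specializes to the other.
\end{remark}

\subsection{The method}
The proofs in \cite{PS03,Ray02,Tam04} find a torsion line bundle that lies on Raynaud's theta divisor \cite{Ray82} in the special fiber and not in the generic one. They use that every point of an abelian variety over $\overline{\bF}_p$ is torsion, which fails if $y$ is not closed. We keep their criterion, a drop in mod $p$ cohomology, and also Tamagawa's idea of using an infinitesimal Torelli theorem. We replace torsion line bundles by local systems of large rank. After passing to a fixed cover of $U_x$, we prove two statements.
\begin{itemize}
\item A triple $\phi=(\phi_0,\phi_1,\phi_2)$ of square matrices over $\bF_p$ gives rise to a tame local system. Its cohomology, after an unramified twist, is governed by finitely many determinants $\det(\phi_0\otimes1+\phi_1\otimes C_1+\phi_2\otimes C_2)$, where the matrices $C_i$ do not depend on $\phi$ (Section~\ref{sec.pencils}).
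\item For a suitable twist, the eigenvalues of linear combinations of $C_1$ and $C_2$ generate fields over which $K$ is algebraic (Theorem~\ref{thm.eigen}).
\end{itemize}
The field $\kappa$ has smaller transcendence degree than $K$. A growth argument then gives a $\phi$ for which all the determinants are nonzero over $K$, while one vanishes over $\kappa$ (Theorem~\ref{thm.formal}).

\begin{convention}
We write $k\coloneqq\overline{\bF}_p$. A sheaf is \emph{acyclic} if all its cohomology vanishes, including $H^0$. If $X$ is a curve over a ring of characteristic $p$, then $X'$ is its base change along the Frobenius of that ring, and likewise for sheaves and divisors on $X$. The relative and absolute Frobenius morphisms are $F\colon X\to X'$ and $F_{\mathrm{abs}}\colon X\to X$. The tangent and canonical sheaves are $\sT$ and $\omega$. Finally, $B\coloneqq F_*\sO_X/\sO_{X'}$ is the bundle of locally exact differentials. It has rank $p-1$ and Euler characteristic $0$.
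\end{convention}

\section{Preliminaries on Frobenius and adapted curves}

\subsection{Frobenius and cohomology}
A vector bundle $\sV$ with a $p$-linear endomorphism $\sigma$ is \emph{unit} if $F_{\mathrm{abs}}^*\sV\to\sV$ is an isomorphism. The functor $\ker(1-\sigma)$ identifies unit bundles with $\bF_p$-local systems; see \cite[Proposition 4.1.1]{Kat73} and \cite{LS77}.

We call a bundle $\sV$ on a smooth projective curve over an algebraically closed field \emph{ordinary} if $H^i(\sV)\to H^i(F_{\mathrm{abs}}^*\sV)$ is bijective for $i=0,1$. Equivalently, $B\otimes\sV'$ is acyclic.

\begin{proposition}\label{pro.criterion}
Let $(\sX,S)$ be a smooth projective pointed curve over $\fo$, and set $\sU=\sX\smallsetminus S$. Let $N$ be prime to $p$, and suppose that all tame covers of $\sU_K$ with ramification indices dividing $N$ extend. Let $(\sV,\sigma)$ be a bundle on $\sX$ with a $p$-linear endomorphism that is unit over $\sU$. Suppose that its local system $\bG$ on $\sU$ becomes unramified after extracting $N$-th roots of local equations of $S$. If $\sigma$ is bijective on $H^1(\sX_K,\sV)$, then it is bijective on $H^0(\sX_\kappa,\sV)$ and on $H^1(\sX_\kappa,\sV)$.
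\end{proposition}

\begin{proof}
On either fiber, $H^1_c(\bG)$ classifies $\bG$-torsors with trivializations over the punctured henselian neighborhoods of the cusps. Such torsors have ramification indices dividing $N$. Hence $H^1_c(\bG)$ is determined by the quotient of $\pi_1^{\mathrm t}$ classifying such covers, its inertia subgroups, and its action on $\bG$. By hypothesis, $\spe$ identifies these data on the two fibers. So $h^1_c(\bG)$ is the same on both.

Write $\gamma$ for the dimension of the largest subspace on which $\sigma$ is bijective. It is additive in exact sequences. On either fiber, with $j$ the open immersion, the sequence of \'etale sheaves
\[
0\to j_!\bG\to\sV(-S)\xrightarrow{1-\sigma}\sV(-S)\to0
\]
is exact, so $h^1_c(\bG)=\gamma\bigl(H^1(\sV(-S))\bigr)$. The map $\sigma$ is injective on $H^0(\sV)$ and hence bijective there. Also $\gamma\bigl(H^0(\sV(-S))\bigr)=0$, since $\sigma$ raises the order of vanishing along $S$. Therefore
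\[
h^1_c(\bG)=-\chi(\sV)-\nu+\gamma\bigl(H^0(\sV|_S)\bigr),\qquad
\nu\coloneqq h^1(\sV)-\gamma\bigl(H^1(\sV)\bigr).
\]
The last term cannot increase under specialization. Thus $\nu_\kappa\leq\nu_K=0$.
\end{proof}

The next statement is a variant of the theorem of Ducrohet--Mehta, proved by their method.

\begin{proposition}\label{pro.periodic}
Let $X$ be a smooth projective curve of genus at least $2$ over $k$. Let $O$ be a dense open subset of the moduli space $M$ of stable bundles of rank $r$ and degree $0$. Then there are $f\geq1$ and $E_j\in O(k)$, for $j\in\bZ/f\bZ$, such that $F_{\mathrm{abs}}^*E_j\cong E_{j+1}$.
\end{proposition}

\begin{proof}
Frobenius-periodic bundles are dense among stable bundles with trivial determinant \cite{DM10}. Twisting by line bundles, we see that $E\mapsto F_{\mathrm{abs}}^*E$ is a dominant rational self-map $\Phi$ of $M$. Shrink $O$ so that $\Phi$ is defined on it. Take a finite field over which $M$, $O$, and $\Phi$ are defined, and let $\mathrm{Fr}$ be its geometric Frobenius.

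By Hrushovski's theorem \cite{Hru04}, \cite[Theorem 0.1]{Var18}, an irreducible self-correspondence of $M$ with dominant projections meets the graph of $\mathrm{Fr}^b$ for $b\gg0$. Thus $\Phi(E)=\mathrm{Fr}^b(E)$ for some $E\in O(k)$. Then $\Phi^j(E)=\mathrm{Fr}^{bj}(E)$ is a periodic sequence in $O(k)$.
\end{proof}

\subsection{Adapted curves}
We fix some constants once and for all.

\begin{setup}\label{setup.constants}
Choose distinct $c_0,\ldots,c_7\in k^\times$ and $\zeta\in k\smallsetminus\{0,1\}$. Choose $u_0,u_1,u_2\in k(t)$ with
\[
u_a(c_{a+3})=\zeta,\qquad u_a(c_i)=1\quad(0\leq i\leq5,\ i\neq a+3).
\]
We require that their zeros and poles be simple and lie in $k^\times\smallsetminus\{c_0,\ldots,c_7\}$, and that their divisors have disjoint supports. A general quotient of two monic sextics with the prescribed values will do. Let $\sA$ be the set of all these zeros and poles. Below, $q=p^e$ is such that $\bF_q$ contains $\sA$, $\zeta$, and the $c_i$. In particular, $q\geq3$ and $u_a\in\bF_q(t)$.
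\end{setup}

\begin{definition}
Let $(X,S)$ be a smooth projective pointed curve over an algebraically closed extension of $k$, with a finite morphism $h\colon X\to\bP^1$. We call it \emph{adapted} if:
\begin{enumerate}
\item $h^{-1}\bigl(\sA\cup\{c_0,\ldots,c_7,\infty\}\bigr)\subset S$, and $h$ is unramified above $\sA$;
\item $h^*c_i=(q+1)D_i$, where the $D_i$ are reduced and linearly equivalent;
\item $g(X)-1>6p\deg h$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem.adapted}
Suppose that $U_x$ lies over the tripod. Then, for some $q$, there are tame covers $X\to X_0\to X_x$, \'etale over $U_x$, with the following properties. The cover $X_0\to X_x$ is Galois and ramified above every cusp, $g(X_0)\geq2$, and $X$ with its set of cusps is adapted.
\end{lemma}

\begin{proof}
Choose such an $X_0$ dominating the given cover $\tilde U$. It carries a nonconstant function $h_0$ such that $h_0$ and $1-h_0$ are units away from the cusps. The zeros of $1-h_0$ have orders dividing some $b$ prime to $p$. Adjoin $(1-h_0)^{1/b}$ to get $X_1$, and set $h_1=1-(1-h_0)^{1/b}$. Then $h_1$ and $1-h_1$ are units away from the cusps, and $1-h_1$ has simple zeros.

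Take $q$ with $q-1>6p\deg h_1$, and adjoin $h=h_1^{1/(q-1)}$. The fibers of $h$ above $\bP^1(\bF_q)$ consist of cusps, and $h$ is unramified above $\bF_q^\times$. Next adjoin the $(q+1)$-th roots of all $(h-c_i)/(h-c_7)$. The resulting curve $X$ satisfies (1) and (2). If $X\to X_1$ has degree $d$, then $g(X)-1\geq d$ and $\deg h=d\deg h_1/(q-1)$. This gives (3).
\end{proof}

\begin{lemma}\label{lem.reduction}
Suppose that an adapted curve over $K$ has a smooth pointed model $\sX$ over a valuation ring of $K$. Then $h$ extends to a finite morphism $\sX\to\bP^1$. Its fibers above $\sA\cup\{c_0,\ldots,c_7,\infty\}$ are the same combinations of cusps as over $K$. In particular, the special fiber is adapted.
\end{lemma}

\begin{proof}
The Picard scheme of $\sX$ is separated. So, for distinct $c,c'\in\sA\cup\{c_0,\ldots,c_7\}$, we can write $h-c=\alpha u$ and $h-c'=\alpha'u'$, where $\alpha,\alpha'\in K^\times$ and $u,u'$ are units on $\sX\smallsetminus S$. Then $\alpha u-\alpha'u'=c'-c$. No two of the reductions of $u$, $u'$, and $1$ are proportional, since their divisors differ. Hence the three coefficients have the same valuation, so $\alpha$ and $\alpha'$ are units. The lemma follows.
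\end{proof}

\section{Tame local systems attached to matrix pencils}\label{sec.pencils}

\subsection{The bundles and their pencils}
Let $\phi=(\phi_0,\phi_1,\phi_2)$ be a triple of $s\times s$ matrices over $k$ such that the block row $(\phi_0\ \phi_1\ \phi_2)$ has rank $s$. For $v=(v_0,v_1,v_2)\in(k^s)^3$, set
\[
\lambda_0=v_0,\quad\lambda_1=v_1,\quad\lambda_2=v_2,\quad\lambda_3=v_0+v_1,\quad\lambda_4=v_0+v_2,\quad\lambda_5=\textstyle\sum_a\phi_av_a .
\]

\begin{definition}
On an adapted curve, or on a family of them, we define for $w\geq1$
\[
V_\phi(w)\coloneqq\ker\Bigl(\sO(wD_6+wD_7)^{3s}\xrightarrow{(\lambda_i)}\bigoplus_{i=0}^5\sO_{wD_i}^{\,s}\Bigr).
\]
This is a bundle of rank $3s$ and degree $0$. We write $V'_\phi(w)$ for the bundle on $X'$ defined by the same $\phi$ and the divisors $D_i'$. By a \emph{weight} we mean one of $1,p,\ldots,q/p$. We set $\phi^0\coloneqq(1,0,0)$, with $s=1$.
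\end{definition}

Let $E$ be a bundle on $X$ such that $B\otimes V'_{\phi^0}(w)\otimes E'$ is acyclic. Let $V^+$ be the rank $3$ bundle on $X'$ obtained by omitting the condition at $D_5'$, and set $H=H^0(B\otimes V^+\otimes E')$. The coordinates $v_a$ give maps
\[
A_a\colon H\to H^0\bigl((B\otimes E')|_{wD_5'}\bigr).
\]
By assumption, $A_0$ is an isomorphism and $H^1(B\otimes V^+\otimes E')=0$. We call the pair $(C_1,C_2)=(A_0^{-1}A_1,A_0^{-1}A_2)$ the \emph{pencil of $E$ in weight $w$}. For every $\phi$, the groups $H^0$ and $H^1$ of $B\otimes V'_\phi(w)\otimes E'$ are the kernel and the cokernel of
\begin{equation}\label{eq.pencil}
\phi_0\otimes1+\phi_1\otimes C_1+\phi_2\otimes C_2 .
\end{equation}
All this commutes with base change. If $\phi$ is defined over $\bF_p$, then $V'_\phi(w)$ is the twist of $V_\phi(w)$. In that case, on a geometric fiber, $V_\phi(w)\otimes E$ is ordinary if and only if \eqref{eq.pencil} is invertible.

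\subsection{The local systems}
The bundles $V_\phi(w)$ need not be Frobenius-periodic. We make them periodic by allowing tame ramification above $\sA$, in a way that contributes nothing to the cokernel of Frobenius.

\begin{proposition}\label{pro.system}
Let $\sX$ be a model over $\fo$ as in Lemma~\ref{lem.reduction}, and let $\phi$ be defined over $\bF_p$. There is a bundle $\sG$ on $\sX$ with a $p$-linear endomorphism $\sigma$ such that:
\begin{enumerate}
\item $\sG$ is unit away from $h^{-1}(\sA)$, and its local system becomes unramified after extracting $(q+1)$-th roots of local equations of $h^{-1}(\sA)$;
\item if $\sE$ is a unit bundle on a geometric fiber, then $\sigma$ is bijective on $H^0(\sG\otimes\sE)$ and $H^1(\sG\otimes\sE)$ if and only if $\sE$ and the $V_\phi(w)\otimes\sE$, for all weights $w$, are ordinary.
\end{enumerate}
\end{proposition}

\begin{proof}
For $a=0,1,2$, choose an idempotent $\pi_a\in M_{3s}(\bF_q)$ such that $1+(\zeta-1)\pi_a$ maps $\ker\lambda_a$ onto $\ker\lambda_{a+3}$. To construct it, extend a basis of the intersection of these two subspaces by vectors $e_i$ and $e_i'$ to bases of each. On each plane $\langle e_i,e_i'\rangle$, use the companion matrix of $(z-1)(z-\zeta)$. On the intersection, and on a complement of the sum, use the identity. Now set
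\[
\Gamma=\prod_{a=0}^2\bigl(1+(u_a-1)\pi_a\bigr),\qquad
\Delta=\bigoplus_{a=0}^2\frac{(t-c_a)(t-c_{a+3})}{(t-c_6)(t-c_7)}\cdot 1_s,\qquad
\Psi=\Gamma\Delta .
\]
We view these elements of $\GL_{3s}(\bF_q(t))$ as matrices of rational functions on $\sX$ via $t=h$.

For $w\in\bZ$, put
\[
L^w=\bigoplus_{a=0}^2\sO\bigl(w(D_6+D_7-D_a-D_{a+3})\bigr)^s .
\]
This is a trivial bundle, and $\Delta L^w=L^{w+q+1}$. For $i\in\{a,a+3\}$, the matrix $\Gamma(c_i)$ maps $\{v_a=0\}$ onto $\ker\lambda_i$, and $\Gamma\equiv\Gamma(c_i)$ modulo $(q+1)D_i$. So, away from $h^{-1}(\sA)$, we have $\Gamma L^w=V_\phi(w)$ for $1\leq w\leq q$. On that open set, it follows that
\begin{equation}\label{eq.swap}
\Psi L^{-1}=V_\phi(q),\qquad\Psi L^{-q}=V_\phi(1).
\end{equation}

At $b\in\sA$, we can write $\Psi=P\,(t-b)^\mu\,\tilde P$. Here $P,\tilde P\in\GL_{3s}(\bF_q[t]_{(t-b)})$, and $(t-b)^\mu$ is diagonal with exponents all in $\{0,1\}$ or all in $\{0,-1\}$. Hence there are $\bF_q$-rational subspaces $R_b$ and $\tilde R_b$ such that, near $b$,
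\[
\sO^{3s}\cap\Psi\sO^{3s}=\{v\mid v(b)\in R_b\},\qquad
\Psi^{-1}\sO^{3s}\cap\sO^{3s}=\{v\mid v(b)\in\tilde R_b\}.
\]
For $0\leq j\leq e$, let $\sV_j\subset V_\phi(p^j)$ consist of the sections whose values along each $h^{-1}(b)$ lie in the Frobenius conjugate $R_b^{(p^j)}$. Define $\sW_j\subset L^{-p^j}$ in the same way, using $\tilde R_b^{(p^j)}$.

Raising coordinates to the $p$-th power maps $\sV_j$ to $\sV_{j+1}$ and $\sW_j$ to $\sW_{j+1}$. By \eqref{eq.swap} and the $\bF_q$-rationality of the subspaces, $\Psi\sW_0=\sV_e$ and $\Psi\sW_e=\sV_0$ on all of $\sX$. With these two identifications, the $p$-th power maps define an endomorphism $\sigma$ of
\[
\sG\coloneqq\bigoplus_{j=0}^{e-1}(\sV_j\oplus\sW_j),
\]
which is unit away from $h^{-1}(\sA)$.

To prove (1), adjoin $\eta=(h-b)^{1/(q+1)}$ near $h^{-1}(b)$. Consider the lattices $\Lambda=P\eta^\mu\sO^{3s}$ and $\tilde\Lambda=\tilde P^{-1}\eta^{-\mu}\sO^{3s}$. The entrywise $q$-th powers of $P$ and $\tilde P$ are congruent to $P$ and $\tilde P$ modulo $\eta^{q+1}$, and the entries of $\mu$ differ by at most $1$. Therefore
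\[
F_{\mathrm{abs}}^{e*}\Lambda=P\eta^{q\mu}\sO^{3s}=\Psi\tilde\Lambda,\qquad
\Psi F_{\mathrm{abs}}^{e*}\tilde\Lambda=\Psi\tilde P^{-1}\eta^{-q\mu}\sO^{3s}=\Lambda .
\]
Thus $\bigoplus_{j<e}F_{\mathrm{abs}}^{j*}(\Lambda\oplus\tilde\Lambda)$ is a unit extension across $\eta=0$.

To prove (2), work on a geometric fiber. The quotient $V_\phi(p^j)/\sV_j$ is a vector bundle on $h^{-1}(\sA)$, which is \emph{reduced}. Frobenius maps it bijectively onto $V_\phi(p^{j+1})/\sV_{j+1}$, and this remains true after tensoring with $\sE$. By the snake lemma, the two injections
\[
\sV_j\otimes\sE\to F_{\mathrm{abs}*}(\sV_{j+1}\otimes\sE),\qquad
V_\phi(p^j)\otimes\sE\to F_{\mathrm{abs}*}F_{\mathrm{abs}}^*\bigl(V_\phi(p^j)\otimes\sE\bigr)
\]
have the same cokernel. This cokernel is acyclic exactly when $V_\phi(p^j)\otimes\sE$ is ordinary. The same argument applies to $\sW_j$ and the trivial bundle $L^{-p^j}$. Summing over $j$ gives (2).
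\end{proof}

\section{Digression on stability and generic vanishing}

In this section, $X$ is an adapted curve over $k$ and $w$ is a weight. We take $s=1$, so that $\phi\in\bP^2(k)$, and we drop $w$ from the notation.

\subsection{The rank three bundles}

\begin{lemma}\label{lem.V}
Every $V_\phi$ is semistable. There is a dense open $\Omega\subset\bP^2$ on which $V_\phi$ is stable and each isomorphism class occurs only finitely often. The same holds for the $V'_\phi$.
\end{lemma}

\begin{proof}
The last statement follows from the others by twisting. Let $\tilde X\to\bP^1$ be the Galois closure of $h$, with group $G$. It suffices to treat the pullbacks $\tilde V_\phi$ to $\tilde X$, which are $G$-equivariant.

The $G$-invariant subbundles of $\tilde V_\phi$ correspond, through their generic fibers, to the subbundles $N\subset\sO_{\bP^1}^3$. Suppose that $N$ has rank $\rho\in\{1,2\}$. The corresponding subbundle has degree
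\[
|G|\bigl(\deg N+\delta(2\rho-\nu)\bigr),\qquad\delta=\frac{w}{q+1}<\frac12,
\]
where $\nu$ is the number of $i\leq5$ such that $\lambda_i$ is nonzero on the fiber $N(c_i)$. Note that $\lambda_0,\ldots,\lambda_4$ are pairwise independent and that any four of them span the dual of $k^3$.

If $\deg N\leq-\rho$, the degree is negative. If $\rho=2$ and $\deg N=-1$, the equations of the fibers of $N$ lie in a two-dimensional space. Then $\nu\geq2$, and the degree is again negative. If $\deg N=0$, then $N$ is constant and $\nu\geq2\rho$. Equality forces $\phi$ to be one of $\lambda_0,\ldots,\lambda_4$, or to vanish on a line where three of them vanish. Since the Harder--Narasimhan filtration is invariant, $\tilde V_\phi$ is always semistable. Moreover, for $\phi$ in a dense open set $\Omega_0$, it has no nonzero proper invariant subbundle of degree $0$.

\begin{claim}\label{cla.finite}
The equivariant projective bundle $\bP(\tilde V_\phi)$ determines $\phi$ up to finitely many choices.
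\end{claim}

\begin{proof}[Proof of claim]
An equivariant isomorphism $\bP(\tilde V_\phi)\cong\bP(\tilde V_\psi)$ is given by some $\alpha\in\GL_3(k(t))$ with $\alpha\tilde V_\phi=\tilde V_\psi(D)$, where $D$ is an invariant divisor. Taking determinants shows that $3D$ is the divisor of an element of $k(t)^\times$. The group of invariant divisors modulo such divisors is finitely generated. So there are only finitely many possible classes $D$.

It remains to see that $\alpha\tilde V_\phi=\tilde V_\psi$ forces $\phi=\psi$. After twisting by $w(\sum_{i\leq5}D_i-D_6-D_7)$, both bundles have $\sO_{\bP^1}^3$ as their sheaf of invariants. Hence $\alpha$ is constant. Taking invariants without the twist shows that $\alpha$ respects the planes $\ker\lambda_i$. The first five of these force $\alpha$ to be scalar, and the sixth gives $\phi=\psi$.
\end{proof}

Let $\phi\in\Omega_0$, and suppose that $\tilde V_\phi$ is not stable. Its socle is invariant, so $\tilde V_\phi$ is polystable, and $G$ permutes its isotypic components transitively. As the rank is $3$, it is either a sum of three nonisomorphic line bundles or a sum of three copies of one.

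Consider the first case. An element of an inertia group acts on the fiber of $\tilde V_\phi$ by a scalar, except above $c_0,\ldots,c_5$. There, a generator has eigenvalues $(1,1,\epsilon)$ with $\epsilon$ of order $q+1\geq4$. Such a matrix cannot permute three independent lines nontrivially: a transposition gives two eigenvalues with ratio $-1$, and a $3$-cycle has scalar cube. (If $p=2$, a transposition is excluded because $q+1$ is odd.) The inertia groups generate $G$, so this contradicts transitivity.

In the second case, $\bP(\tilde V_\phi)=\tilde X\times\bP^2$, and $G$ acts on $\bP^2$ through an irreducible projective representation. There are finitely many of these up to conjugacy. By Claim~\ref{cla.finite}, only finitely many $\phi$ occur. Remove them from $\Omega_0$ to obtain $\Omega$.

Finally, an isomorphism between stable bundles is unique up to a scalar, so its projectivization is equivariant. Claim~\ref{cla.finite} then gives the remaining assertion.
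\end{proof}

\subsection{Tensoring with exact differentials}
If $p>2$, set $Y=X'$ and $G(V)=B\otimes V$ for a bundle $V$ on $X'$. If $p=2$, then $B$ is a line bundle and carries too little information. In that case, set $Y=X''$ and $G(V)=F_*(B\otimes V)$. In both cases, we write $G_\phi\coloneqq G(V'_\phi)$. The stability argument below is that of Joshi \cite{Jos04} and Sun \cite{Sun08}.

\begin{lemma}\label{lem.G}
The bundles $G(\sO)$ and $G_\phi$ are semistable with $\chi=0$. If $V'_\phi$ is stable, so is $G_\phi$. Moreover, $\Hom(G_\phi,G_\psi)=\Hom(V'_\phi,V'_\psi)$. If $p>2$, the action of vector fields on $B$ induces an injection $H^1(X,\sT)\to\Ext^1(G_\phi,G_\phi)$.
\end{lemma}

\begin{proof}
Let $p=2$. On curves of genus at least $2$, the functor $F_*$ preserves semistability and stability \cite[Theorem 2.2]{Sun08}. A map $F_*W_1\to F_*W_2$ is a differential operator $W_1\to W_2$ of order at most $1$. If $W_1$ and $W_2$ are semistable of the same slope, its symbol lies in $\Hom(W_1,W_2\otimes\sT)=0$. This proves the lemma for $p=2$.

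Let $p>2$. Since $pw\leq q$, there are line bundles $L_-\subset L_+$ on $X$, independent of $\phi$, with
\begin{equation}\label{eq.sandwich}
L_-^{\oplus3}\subset F^*V'_\phi\subset L_+^{\oplus3},\qquad
\deg L_+\leq2\deg h,\qquad\deg L_+-\deg L_-\leq6\deg h .
\end{equation}
Let $V$ be $\sO$ or $V'_\phi$, and let $N\subset B\otimes V$ be a subbundle with $\chi(N)\geq0$.

The canonical filtration of $F^*B$ has graded pieces $\omega^i$ for $1\leq i\leq p-1$. For $i\geq2$, the canonical connection maps the $i$-th piece isomorphically to the $(i-1)$-st piece tensored with $\omega$. Since $F^*N$ is horizontal, its graded pieces $N_i\subset\omega^i\otimes F^*V$ have ranks $r_1\geq\cdots\geq r_{p-1}$. By \eqref{eq.sandwich},
\[
p\,\chi(N)\leq(g(X)-1)\sum_i r_i(2i-p)+6(p-1)\deg h .
\]
Unless all the $r_i$ are equal, the sum is at most $-1$, and the right-hand side is negative because $X$ is adapted. So all the $r_i$ equal some $\rho$.

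Now $N$ lies in the kernel of the Cartier operator $F_*N_1\to\omega_{X'}\otimes V$. The image of this map has rank at most $p\rho-(p-1)\rho=\rho$. It therefore lies in $\omega_{X'}\otimes N_0$ for a subbundle $N_0\subset V$ of rank at most $\rho$. Duality for $F$ gives $N_1\subset\omega\otimes F^*N_0$, whence $N\subset B\otimes N_0$. Comparing ranks, $N=B\otimes N_0$, so $\chi(N)=(p-1)\deg N_0$. This proves the statements on semistability and stability.

Next, let $\mathcal D$ be the bundle on $X'$ of differential operators on $\sO_X$ of order at most $p-2$ that kill $1$. It is filtered with graded pieces $F_*\sT^i$ for $1\leq i\leq p-2$. We claim that
\[
\sO_{X'}\oplus\mathcal D\to\sEnd(B)
\]
is an isomorphism. Both sides have rank $(p-1)^2$. An element of the kernel on a fiber is an operator $P$ on $k[z]/(z^p)$ of order at most $p-2$ with $\partial P=0$. The operators $z^j\partial^i$ with $i,j<p$ are linearly independent, so $P=0$.

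By \eqref{eq.sandwich}, both $\mathcal{H}om(F^*V'_\phi,F^*V'_\psi)$ and $\sEnd(F^*V'_\phi)/\sO$ embed in sums of line bundles of degree at most $6\deg h$. Hence they have no sections after tensoring with $\sT^i$ for $i\geq1$. This gives the statement on homomorphisms. It also shows that both maps
\[
H^1(\sT)\to H^1\bigl(\sT\otimes\sEnd(F^*V'_\phi)\bigr)\to H^1\bigl(\mathcal D\otimes\sEnd(V'_\phi)\bigr)
\]
are injective. The last group is a direct summand of $\Ext^1(G_\phi,G_\phi)$.
\end{proof}

\subsection{Quotients of a general bundle}
Semistable bundles with $\chi=0$ form an abelian category whose simple objects are the stable ones. The following dimension count is of the kind used to produce theta divisors; cf.\ \cite{Fal93,Pop01}.

\begin{lemma}\label{lem.count}
Let $(\sN_b)_{b\in P}$ be a finite type family of semistable bundles on $Y$ with $\chi=0$. Suppose that $\dim\End(\sN_b)>\dim P$ for all $b$. If $r\gg0$, a general stable bundle $E$ of rank $r$ and degree $0$ has the following property. For every $b$, the image of every map $E^\vee\to\sN_b$ is a proper subsheaf with $\chi=0$.
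\end{lemma}

\begin{proof}
Fix a nonzero bundle $I$ of rank less than $r$. Consider the stack of bundles $E$ of rank $r$ and degree $0$ with a surjection $E^\vee\to I$. It maps to the stack of possible kernels $J$, which has dimension $-\chi(J,J)$. The fibers are the stacks of extensions of $I$ by $J$, of dimension $-\chi(I,J)$. Its dimension is therefore
\[
-\chi(E^\vee,J)=r^2(g(Y)-1)+r\chi(I).
\]
The automorphism group of $I$ acts freely on the surjections from a given $E^\vee$. So the bundles $E$ admitting such a surjection have codimension at least $\dim\End(I)-r\chi(I)$.

Now let $I\subset\sN_b$ be a nonzero image of a stable $E^\vee$. Then $\deg I\geq0$ and $\chi(I)\leq0$. Such pairs $(b,I)$ are parametrized by a relative Quot scheme of finite type, which does not depend on $r$. For $r\gg0$, the pairs with $\chi(I)<0$ thus account for a locus of positive codimension. So do the pairs with $I=\sN_b$, by hypothesis.
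\end{proof}

\section{Variation of the pencils}

\begin{setup}\label{setup.family}
Let $X\to X_0\to X_x$ be as in Lemma~\ref{lem.adapted}, and let $m\geq1$ be the transcendence degree of $K$. Choose a smooth connected $k$-variety $T$ of dimension $m$, unramified over the moduli stack of pointed curves, whose geometric generic point is $U_x$. Thus $K$ is an algebraic closure of $k(T)$. Replacing $T$ by an \'etale $T$-scheme, we may assume that the covers and their cusps extend over $T$.

Fix a closed point $o\in T$, and let $R\subset K$ be the strict henselization of $T$ at $o$. The fiber $X_o$ is adapted, by Lemma~\ref{lem.reduction}. The curve $Y$ and the bundles $G_\phi$ are defined over $T$.
\end{setup}

\subsection{First-order variation}

\begin{lemma}\label{lem.KS}
The Kodaira--Spencer map $T_oT\to H^1(X_o,\sT)$ is injective.
\end{lemma}

\begin{proof}
Suppose that a tangent vector deforms $X_o$ trivially, and let $\pi\colon X_o\to X_{0,o}$ be the cover. The class of the deformation of $X_{0,o}$ then dies in $H^1(\sT\otimes\pi_*\sO)$. On the Galois closure of $\pi$, the bundle $\pi_*\sO/\sO$ embeds in a trivial bundle. So $\sT\otimes(\pi_*\sO/\sO)$ has no sections, and $X_{0,o}$ deforms trivially.

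As $X_{0,o}$ has no vector fields, the action of its Galois group over $X_x$ is constant in this deformation. Hence so are the quotient curve and the fixed loci of the inertia groups. The images of these fixed loci are all the marked points. So the pointed curve deforms trivially, and the tangent vector is zero.
\end{proof}

We regard a self-extension of a bundle on $Y_o$ as a bundle on $Y_o\times\Spec k[\varepsilon]$, where $\varepsilon^2=0$.

\begin{lemma}\label{lem.arc}
There are a constructible subset $\Xi$ of a finite-dimensional vector space and, for each weight, an algebraic family of nonsplit extensions on $Y_o$,
\[
0\to G_\phi\to\tilde G_{\phi,\xi}\to G_\phi\to0\qquad(\phi\in\bP^2,\ \xi\in\Xi),
\]
with the following property. Let $R\to k[[\tau]]$ be a local $k$-homomorphism that does not factor through $k$. Then there are $d\geq1$ and $\xi\in\Xi$ such that, modulo $\tau^{d+1}$:
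\begin{enumerate}
\item $Y$ is constant, and so is the twist to $Y$ of any bundle on $X_R$;
\item for all $\phi\in\bP^2(k)$, the bundle $G_\phi$ is the base change of $\tilde G_{\phi,\xi}$ along $\varepsilon\mapsto\tau^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_0$ be maximal such that the homomorphism factors through $k$ modulo $\tau^{d_0}$. Modulo $\tau^{d_0+1}$, it is then given by a nonzero tangent vector $v$, via $\varepsilon\mapsto\tau^{d_0}$. Any $j$-fold Frobenius twist is constant modulo $\tau^{p^jd_0}$.

Let $p>2$. Take $\Xi=T_oT\smallsetminus\{0\}$, $d=d_0$, and $\xi=v$. Along $v$, the curve $X'$ and the bundle $V'_\phi$ are constant. If $X$ is glued by the automorphisms $1+\varepsilon\theta_{ij}$, then so is $B$. Hence the class of the deformation of $G_\phi$ is the image of the Kodaira--Spencer class of $v$. It is nonzero by Lemmas~\ref{lem.KS} and~\ref{lem.G}.

Let $p=2$. Consider the first-order deformations of the triple $(X'_o,S'_o,B)$, where $B$ is an abstract line bundle. Let $\Xi$ consist of those that deform $X'_o$ nontrivially, together with those that deform only $B$, and do so nontrivially. Each $\xi\in\Xi$ deforms $W=B\otimes V'_\phi$, and hence deforms $G_\phi=F_*W$ on the constant curve $Y_o$. This defines $\tilde G_{\phi,\xi}$.

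Let $d\leq2d_0$ be maximal such that $B$ is constant modulo $\tau^d$. Modulo $\tau^{d+1}$, the triple comes from a first-order deformation $\xi$. If $d<2d_0$, then $\xi$ deforms only $B$, nontrivially. If $d=2d_0$, then $\xi$ deforms $X'_o$ nontrivially, by Lemma~\ref{lem.KS}. So $\xi\in\Xi$ and (2) holds. Part (1) holds because $4d_0\geq d+1$.

It remains to see that $\tilde G_{\phi,\xi}$ does not split. Let $\mathrm{At}(W)$ be the sheaf of first-order operators on $W$ with scalar symbol. The deformation of $(X'_o,W)$ has a class in $H^1(\mathrm{At}(W))$. This class is nonzero if $X'_o$ moves. If only $B$ moves, it is nonzero because $W$ has odd rank and $H^0(\sT)=0$. The class of $\tilde G_{\phi,\xi}$ is its image under the inclusion $F_*\mathrm{At}(W)\subset\sEnd(F_*W)$. The quotient is $F_*\bigl(\sT\otimes(\sEnd(W)/\sO)\bigr)$, a direct summand of $F_*(\sT\otimes\sEnd W)$. It has no sections, since $W$ is semistable. So the map on $H^1$ is injective.
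\end{proof}

\subsection{Eigenvalues}

\begin{theorem}\label{thm.eigen}
Work in Setup~\ref{setup.family}. There is a nonzero unit bundle $\sE$ on $X_K$, with a decomposition $\sE=\bigoplus_jE_j$ as a vector bundle, such that for every weight $w$:
\begin{enumerate}
\item $\sE$ and $V_{\phi^0}(w)\otimes\sE$ are ordinary;
\item if $(C_1,C_2)$ is the pencil of $E_j$ in weight $w$, then there are $k$-linear combinations $Z_1,\ldots,Z_l$ of $C_1$ and $C_2$ such that, for every choice of eigenvalues $z_i$ of $Z_i$, the field $k(z_1,\ldots,z_l)$ has transcendence degree $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $l=\dim\Xi+1$, and fix a weight. By Lemmas~\ref{lem.V} and~\ref{lem.G}, the assignment $\phi\mapsto G_\phi$ is a quasi-finite map from a dense open subset of $\bP^2$ to a moduli space of stable bundles on $Y_o$. So we can choose lines $\ell_1,\ldots,\ell_l$ through $\phi^0$ whose images are curves with distinct closures. Then there is a finite set $\Sigma\ni\phi^0$ with the following property: for any $\phi^{(i)}\in\ell_i\smallsetminus\Sigma$, the bundles $G_{\phi^{(1)}},\ldots,G_{\phi^{(l)}}$ are stable and pairwise nonisomorphic.

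\begin{claim}\label{cla.good}
For $r\gg0$, a general stable bundle $E$ on $Y_o$ of rank $r$ and degree $0$ satisfies:
\begin{enumerate}
\item[(a)] $G(\sO)\otimes E$ is acyclic, and so is $G_\phi\otimes E$ for $\phi\in\Sigma$;
\item[(b)] there are no $\xi\in\Xi$ and $\phi^{(i)}\in\ell_i\smallsetminus\Sigma$ such that, for every $i$, the bundle $\tilde G_{\phi^{(i)},\xi}\otimes E$ has a section with nonzero image in $G_{\phi^{(i)}}\otimes E$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of claim]
For (a), apply Lemma~\ref{lem.count}, with $P$ a point, to each stable factor of these finitely many bundles. For (b), apply it to
\[
\sN=\bigoplus_i\tilde G_{\phi^{(i)},\xi},\qquad P=\Xi\times\prod_i(\ell_i\smallsetminus\Sigma).
\]
Here $\dim P=2l-1$ and $\dim\End(\sN)\geq2l$. Sections as in (b) would give a map $E^\vee\to\sN$ whose image $I$ is a proper subobject with $\chi=0$. This $I$ maps onto each $G_{\phi^{(i)}}$. As these are nonisomorphic simple objects, $I$ maps onto their direct sum. The extensions do not split, so this sum is the largest semisimple quotient of $\sN$. Hence $I=\sN$, a contradiction.
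\end{proof}

By Proposition~\ref{pro.periodic}, there is a cycle $(E_j)_{j\in\bZ/f\bZ}$ on $X_o$ whose twists to $Y_o$ satisfy Claim~\ref{cla.good} for all weights. It corresponds to an $\bF_{p^f}$-local system. Since $\pi_1(X_o)=\pi_1(X_R)$, it lifts to a cycle on $X_R$, which we still denote by $(E_j)$. Set $\sE=\bigoplus_jE_j$. For $p=2$, we have $E_j'=F^*E''_{j-1}$. So, for every $p$,
\begin{equation}\label{eq.projection}
R\Gamma(X',B\otimes V\otimes E_j')=R\Gamma(Y,G(V)\otimes E),
\end{equation}
where $E$ is the twist to $Y$ of a member of the cycle. By (a), this complex vanishes over $R$ for $V=\sO$ and for $V=V'_{\phi^0}$. This proves (1), and shows that the pencil $(C_1,C_2)$ of $E_j$ is defined over $R$.

Write $\ell_i\smallsetminus\{\phi^0\}=\{(-z:\alpha_i:\beta_i)\mid z\in k\}$, and set $Z_i=\alpha_iC_1+\beta_iC_2$. Let $z_i\in K$ be an eigenvalue of $Z_i$. Then $\tilde R=R[z_1,\ldots,z_l]$ is a domain finite over the henselian ring $R$. It is thus local of dimension $m$, with residue field $k$. Let $\bar z_i\in k$ be the residue of $z_i$.

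Suppose that $k(z_1,\ldots,z_l)$ has transcendence degree less than $m$. The ideal generated by the $z_i-\bar z_i$ cannot be primary to the maximal ideal of $\tilde R$. Otherwise, $m$ linear combinations of these elements would form a system of parameters, and so be algebraically independent over $k$. The ideal therefore lies in a prime with one-dimensional quotient. Normalizing and completing this quotient gives a map $\tilde R\to k[[\tau]]$ that sends each $z_i$ to $\bar z_i$, and whose restriction to $R$ does not factor through $k$.

Set $\phi^{(i)}=(-\bar z_i:\alpha_i:\beta_i)$. Over $k[[\tau]]$, the matrix $Z_i-\bar z_i$ has determinant zero, so it kills a vector that is nonzero modulo $\tau$. By \eqref{eq.pencil} and \eqref{eq.projection}, the bundle $G_{\phi^{(i)}}\otimes E$ has a section over $k[[\tau]]$ that is nonzero on the closed fiber. By (a), $\phi^{(i)}\notin\Sigma$.

Take $d$ and $\xi$ from Lemma~\ref{lem.arc}, and reduce these sections modulo $\tau^{d+1}$. Discarding the terms $\tau,\ldots,\tau^{d-1}$ is a $k[\varepsilon]$-linear retraction $k[\tau]/(\tau^{d+1})\to k[\varepsilon]$. Applying it gives, for every $i$, a section of $\tilde G_{\phi^{(i)},\xi}\otimes E$ with nonzero image in $G_{\phi^{(i)}}\otimes E$. This contradicts (b).
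\end{proof}

\section{Specialization of fundamental groups}

\subsection{A formal theorem on pencils}
The next argument compares Gelfand--Kirillov dimensions of matrix algebras. It ends with Higman's linearization trick \cite{Hig40}.

\begin{theorem}\label{thm.formal}
Let $K$ and $\kappa$ be algebraically closed extensions of $k$, where $\kappa$ has transcendence degree less than $m$. Let $C_1,C_2$ be endomorphisms of a finite-dimensional $K$-vector space. Suppose that, on each simple subquotient of this pair, some $k$-linear combinations $Z_1,\ldots,Z_m$ of $C_1$ and $C_2$ have respective eigenvalues $z_1,\ldots,z_m$ that are algebraically independent over $k$. Let $\bar C_1,\bar C_2$ be endomorphisms of a nonzero finite-dimensional $\kappa$-vector space.

Then there are square matrices $\phi_0,\phi_1,\phi_2$ over $\bF_p$ such that \eqref{eq.pencil} is invertible for $(C_1,C_2)$ and singular for $(\bar C_1,\bar C_2)$.
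\end{theorem}

\begin{proof}
Let $\fp\subset\bF_p\langle x_1,x_2\rangle$ be the ideal of noncommutative polynomials that vanish at $(\bar C_1,\bar C_2)$. The entries of the $\bar C_i$ generate a commutative $\bF_p$-algebra of dimension at most $m-1$. Hence, modulo $\fp$, the words of length at most $b$ span a space of dimension $O(b^{m-1})$.

\begin{claim}
The ideal $\fp$ kills no simple subquotient of $(C_1,C_2)$.
\end{claim}

\begin{proof}[Proof of claim]
Suppose that it kills one, of dimension $d$. By Burnside's theorem, the images of some finite set $\mathcal B$ of words form a basis of $M_d(K)$. To $f=\sum c_\alpha t^\alpha\in k[t_1,\ldots,t_m]$, attach the family of matrices
\[
\sum_\alpha c_\alpha\,Z_1^{\alpha_1}y_1Z_2^{\alpha_2}y_2\cdots y_{m-1}Z_m^{\alpha_m}\qquad(y_1,\ldots,y_{m-1}\in\mathcal B).
\]
Suppose that they all vanish. By multilinearity, they also vanish when the $y_i$ are matrix units. This says that $\sum c_\alpha Z_1^{\alpha_1}\otimes\cdots\otimes Z_m^{\alpha_m}=0$. Evaluating on a tensor product of eigenvectors gives $f(z_1,\ldots,z_m)=0$, and so $f=0$.

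Thus the polynomials of degree at most $b$ embed in a fixed number of copies of the $k$-span of the images of the words of length at most $b+O(1)$. This gives $\binom{b+m}{m}=O(b^{m-1})$, which is absurd.
\end{proof}

The algebra $K\langle x_1,x_2\rangle$ surjects onto the product of the matrix algebras of the distinct simple subquotients. The $K$-span of the image of $\fp$ is a two-sided ideal of this product. By the claim, it is the whole product. So there are $f_1,\ldots,f_\nu\in\fp$ such that $\det\bigl(\sum_i\gamma_if_i(C_1,C_2)\bigr)$ is a nonzero polynomial in $\gamma_1,\ldots,\gamma_\nu$.

The zeros of this polynomial in $k^\nu$ lie on a hypersurface defined over $\bF_p$. To see this, expand its coefficients in a $k$-basis of $K$ and take the norm of a nonzero component. Choose $\gamma\in\bF_{p^a}^\nu$ off this hypersurface. Let $\Gamma_i\in M_a(\bF_p)$ represent multiplication by $\gamma_i$ on $\bF_{p^a}$, and set $\Theta=\sum_i\Gamma_if_i\in M_a(\fp)$. Then $\Theta(\bar C_1,\bar C_2)=0$. On the other hand, $\det\Theta(C_1,C_2)$ is the product of the values of our polynomial at the conjugates of $\gamma$, so it is nonzero.

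Finally, elementary row and column operations transform
\[
\begin{pmatrix}u+vw&0\\0&1\end{pmatrix}\quad\text{into}\quad\begin{pmatrix}u&v\\-w&1\end{pmatrix}.
\]
Applying this repeatedly, we transform the direct sum of $\Theta$ and an identity matrix into a matrix $\phi_0+\phi_1x_1+\phi_2x_2$ with linear entries. These operations do not affect invertibility at any pair of matrices.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem A]
Take $X\to X_x$ and $q$ as in Lemma~\ref{lem.adapted}. Let $N$ be $q+1$ times the least common multiple of the ramification indices of $X\to X_x$. Suppose that all tame covers of $U_x$ with ramification indices dividing $N$ extend. Then $X$ has a smooth pointed model $(\sX,S)$ over $\fo$, and all tame covers of $X\smallsetminus S$ with ramification indices dividing $q+1$ extend. In particular, the unit bundle $\sE$ of Theorem~\ref{thm.eigen} extends to a unit bundle on $\sX$.

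We claim that there is a triple $\phi$ over $\bF_p$ such that:
\begin{itemize}
\item $V_\phi(w)\otimes\sE$ is ordinary on $\sX_K$ for every weight $w$;
\item $V_\phi(1)\otimes\sE$ is not ordinary on $\sX_\kappa$.
\end{itemize}
If $V_{\phi^0}(1)\otimes\sE$ is not ordinary on $\sX_\kappa$, take $\phi=\phi^0$. Otherwise, $\sE_\kappa$ has a pencil $(\bar C_1,\bar C_2)$ in weight $1$. Let $(C_1,C_2)$ be the direct sum of the pencils over $K$ of all the $E_j$ in all weights. Each simple subquotient of this sum is a subquotient of one summand. By Theorem~\ref{thm.eigen}(2), the sum satisfies the hypothesis of Theorem~\ref{thm.formal}. Since $y\neq x$, the valuation is nontrivial, so $\kappa$ has transcendence degree less than $m$. Let $\phi$ be the triple given by Theorem~\ref{thm.formal}. Its block row has full rank, because \eqref{eq.pencil} is invertible over $K$. This proves the claim.

Let $\sG$ be the bundle attached to $\phi$ by Proposition~\ref{pro.system}. Then $\sigma$ is bijective on the cohomology of $\sG\otimes\sE$ over $K$, but not over $\kappa$. This contradicts Proposition~\ref{pro.criterion}, applied with $q+1$ in place of $N$.
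\end{proof}

\begin{proof}[Proof of Theorem B]
We check that $U_x$ lies over the tripod. This is clear in case (3) and for $g=0$.

Let $g=1$, and take a puncture as the origin of $E=X_x$. Pull back by multiplication by an integer $b\geq5$ prime to $2p$. The cusps now include $E[b]$. The double cover $E\to E/\{\pm1\}\cong\bP^1$ has at least three unramified fibers contained in $E[b]$. Move their images to $0$, $1$, and $\infty$.

In case (2), let $e_1,e_2,e_3$ be roots of $f$. Adjoining the $d$-th roots of $(u-e_i)/(u-e_3)$, for $i=1,2$, gives an \'etale cover of $X_x$. Its function field contains an extension of $K(u)$ of genus $0$ and degree at least $3$ that is unramified above $u=\infty$. For $d\geq3$, this extension is generated by one of the two roots; for $d=2$, by both. The cover maps to this genus $0$ curve. Above $u=\infty$, the fibers of the map consist of cusps, with ramification indices dividing $d$. Move three of the points above $u=\infty$ to $0$, $1$, and $\infty$.

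For the last statement, the tame fundamental group of a hyperbolic curve in characteristic $p$ determines its type $(g,n)$ \cite[Theorem 0.1]{Tam03}. The moduli point of the curve thus lies in $M_{g,n}$, which is the closure of $x$. By (1), it equals $x$.
\end{proof}

\begin{proof}[Proof of Theorem C]
The cover $Z$ extends, because it is Galois of degree prime to $p$ \cite[Expos\'e XIII]{SGA1}. Suppose that $\pi_1^{\text{\'et}}(Z)\cong\pi_1^{\text{\'et}}(Z_\kappa)$. Then the specialization map of $Z$ is an isomorphism. So every \'etale cover of $Z$, viewed as a tame cover of $U_x$, extends. By Abhyankar's lemma, these covers dominate all connected tame covers of $U_x$ with ramification indices dividing $N$. This contradicts Theorem A.
\end{proof}

\begin{question}
Does $\Pi_x\not\cong\Pi_y$ hold whenever some tame cover of $U_x$ dominates a hyperbolic curve defined over $\overline{\bF}_p$? If that curve is projective, there are no cusps to play the role of $h^{-1}(\sA)$ in Proposition~\ref{pro.system}, and our proof does not apply.
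\end{question}

\end{document}
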